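\documentclass[preprint,a4paper,11pt]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newdefinition{remark}{Remark}
\newproof{proof}{Proof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{frontmatter}
\title{On Optimal Multi-Item Mechanisms Without Ironing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider revenue-optimal Bayesian mechanisms for selling several items to several independent buyers. For one item, Myerson's regularity condition makes the global incentive constraints redundant. We prove a multi-dimensional counterpart. If each buyer's valuation vector is Gaussian, with any mean and any nonsingular covariance, then the first-order relaxation is exact for any number of buyers, any number of items, and any feasibility constraint. The same holds for multivariate Student distributions with finite variance. It also holds for additive buyers whose values are independent and belong to a nonparametric class that includes the uniform distribution on $[0,1]$ and all log-concave Beta distributions. In each case the optimal revenue is the infimum of the expected virtual surplus over unironed virtual valuations. As an application, we solve the two-item single-buyer problem for every bivariate Gaussian, with or without the unit-demand constraint. The optimal menu is an explicit function of at most three prices, and it is either deterministic or contains a continuum of lotteries.
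\end{abstract}
\end{frontmatter}

\section{Introduction}

This paper studies when the global incentive constraints can be dropped from the design of a revenue-optimal multi-item mechanism. For one item, Myerson \cite{Mye81} showed that the buyers' first-order conditions suffice whenever the distributions are regular. With several items, the global constraints say that each buyer's utility is a convex function of his valuation. The multiplier of this constraint goes by the names of ironing, sweeping and shuffling. It usually has to be guessed together with the mechanism, and it is a principal obstacle to exact solutions.

We show that the constraint is redundant in two broad settings. The first includes all Gaussian valuations, a standard model of demand in the study of bundling \cite{Sch84}. The second includes the usual benchmark of auction theory, additive buyers with independent values uniform on $[0,1]$.

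\subsection{Prior work}

Our starting point is the paper of Thirumulanathan, Sundaresan and Narahari \cite{TSN19}. Extending Pavlov \cite{Pav11}, they solve the two-item unit-demand problem for uniform distributions on $[c,c+b_1]\times[c,c+b_2]$. They first try the transport dual of \cite{DDT17,KF16}, and set it aside because the shuffling measure changes form from one example to the next. They ask for a systematic way to handle this measure, and for a way to find the exclusion region for other distributions.

The relaxation without convexity was studied by Rochet and Chon\'e \cite{RC98}. They found that its solution is often not convex, and concluded that bunching is a robust feature of multi-dimensional screening. For uniform densities and quadratic cost, McCann, Rankin and Zhang \cite{MRZ24} show that all bunches reach the boundary of the support, and that the relaxed solution on the unit square is convex. Giannakopoulos and Koutsoupias \cite{GK18a,GK18b} derive a weak dual from the relaxation for any number of additive buyers. They prove it exact for one buyer with up to six uniform items, and for one buyer with two items under sufficient conditions. Armstrong \cite{Arm96} and Haghpanah and Hartline \cite{HH15} give conditions, tied to the cost or to a given mechanism, under which the problem becomes one-dimensional.

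For several buyers, strong duality is known for finite type spaces \cite{CDW16}, and for symmetric additive buyers with continuous types \cite{KSTZ22}. These duals keep the global constraints, so their virtual valuations are ironed. Exact optimal auctions are known for two-point values \cite{Yao17,LLW26} and, in dominant strategies, for two buyers and two items uniform on $[c,c+1]$ with $c$ large \cite{OM26}. Optimal menus are generically infinite even for one buyer \cite{LNP26}. We know of no earlier class of continuous distributions for which the relaxation has been proved exact for all numbers of buyers and items.

\subsection{Our contributions}

\begin{enumerate}
\item[(i)] We give a regularity condition on a buyer's density alone, satisfied by Gaussian and Student distributions, under which the relaxation is exact for every feasibility constraint (Theorem \ref{thm:main}). The buyers may be asymmetric, and each buyer's values may be correlated across items.
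\item[(ii)] We prove the same for additive buyers with independent values of \emph{beta type}. Here every optimal auction awards each item according to the highest unironed virtual value.
\item[(iii)] We show that there is no bunching among participating types when valuations are Gaussian and the cost is smooth and strongly convex (Corollary \ref{cor:bunch}).
\item[(iv)] We find the optimal menu for one buyer and two jointly Gaussian items, for both unit-demand and additive valuations (Theorem \ref{thm:two}).
\end{enumerate}

\subsection{Our method}

We first take one buyer and replace the feasibility constraint by a smooth convex cost. The relaxed problem is then an obstacle problem. We show that its least \emph{convex} supersolution is a solution. The key step is that the convex envelope of a supersolution is again a supersolution. This idea is due to Alvarez, Lasry and Lions \cite{ALL97}, and the concavity conditions behind it go back to Korevaar \cite{Kor83} and Kennington \cite{Ken85}. What we observe is that, for the screening equation, one condition on the density makes the argument work for all costs at once.

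This uniformity yields a rearrangement theorem. Any nonnegative utility function can be replaced by a convex one with no less revenue and a less dispersed allocation. We then implement the new allocations by resampling the buyers' reports. The use of dispersion to express feasibility follows \cite{HR15,KSTZ22}, and the resampling is in the spirit of \cite{HKM15}.

Section \ref{sec:model} states the main theorem. Section \ref{sec:env} treats smooth costs, and Section \ref{sec:many} completes the proof. Section \ref{sec:two} solves the two-item problem, and Section \ref{sec:end} concludes.

\section{Exploring The First-Order Approach}\label{sec:model}

There are $N$ buyers and $n$ items. Buyer $i$ has a valuation $z^i$ in an open convex set $D^i\subseteq\R^n$. Its density $f^i$ is positive and $C^1$ on $D^i$, with finite second moment. Valuations are independent across buyers. An outcome is a point $x=(x^1,\dots,x^N)$ of a compact convex set $X\subset(\R^n)^N$ containing $0$, and is worth $z^i\cdot x^i$ to buyer $i$. Unit-demand and supply constraints are encoded in $X$. We drop the index $i$ when only one buyer is under discussion.

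A mechanism consists of an allocation rule $x:\prod_iD^i\to X$ and payments. Let $q^i(z^i)=\E[x^i\mid z^i]$, let $t^i$ be the interim payment, and put $u^i(z)=z\cdot q^i(z)-t^i(z)$. The mechanism is Bayesian incentive compatible if and only if each $u^i$ is convex with $q^i(z)\in\partial u^i(z)$ for all $z$ \cite{Roc87}. It is interim individually rational if each $u^i\ge0$. Writing
\[
R(u)=\E[z\cdot\nabla u(z)-u(z)],
\]
the seller's problem is\footnote{Null sets are harmless. At a type $z$ where (b) fails, take types $z_j\to z$ where it holds, and replace $x(z,\cdot)$ by a weak limit of $x(z_j,\cdot)$. The resulting interim allocation lies in $\partial u^i(z)$.}
\begin{align}\label{eq:primal}
&\max_{x,\,u^1,\dots,u^N}\ \sum_iR^i(u^i)\\
\text{subject to}\quad
&(a)\ u^i\text{ convex},\nonumber\\
&(b)\ u^i\text{ Lipschitz and }\nabla u^i=q^i\text{ a.e.},\nonumber\\
&(c)\ u^i\ge0.\nonumber
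\end{align}
The \emph{relaxed problem} omits (a).

Let $\cW$ be the set of nonnegative $w\in W^{1,2}_{loc}(D)$ with $\E[w+|\nabla w|^2]<\infty$. We call $\phi\in L^2(f;\R^n)$ a \emph{virtual valuation} if
\begin{equation}\label{eq:virtual}
R(w)\le\E[\phi\cdot\nabla w]\quad\text{for all }w\in\cW.
\end{equation}
This is a weak form of the pointwise inequality $f+\dv(f\,(z-\phi))\ge0$. For $n=1$, Myerson's function $z-(1-F)/f$ solves the corresponding equation. The duals in \cite{DDT17,KF16,KSTZ22} test only against convex $w$, and this extra freedom is what the shuffling measure represents. Condition \eqref{eq:virtual} does not allow it.

We now define our two classes of distributions. Put
\begin{equation}\label{eq:B}
B(z,\xi)=n+1+(z-\xi)\cdot\nabla\log f(z),\qquad z\in D,\ \xi\in\R^n.
\end{equation}
For $n=2$, the inequality $B(z,0)\ge0$ is the power rate condition of \cite{Pav11,TSN19}.

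\begin{definition}
The density $f$ is \emph{regular} if $D=\R^n$ and, for every $\xi\in\R^n$, the set $K_\xi=\{z:B(z,\xi)\ge0\}$ is compact and convex, and the function $1/B(\cdot,\xi):K_\xi\to(0,\infty]$ is convex.
\end{definition}

Every nondegenerate Gaussian is regular, because $B=n+1-(z-\xi)\cdot\Sigma^{-1}(z-m)$ is a strictly concave quadratic in $z$. So is every Student distribution with $\gamma>2$ degrees of freedom. In that case $f\propto g^{-(\gamma+n)/2}$ with $g=\gamma+(z-m)\cdot\Sigma^{-1}(z-m)$, and $B=A/g$, where
\[
A=(n+1)g-(\gamma+n)(z-\xi)\cdot\Sigma^{-1}(z-m)
\]
is a strictly concave quadratic. Since $\sqrt g$ is convex, so is $(\sqrt g)^2/A$ on $\{A\ge0\}$.

\begin{definition}
A positive $C^1$ density $g$ on a bounded interval $(0,T)$ is of \emph{beta type} if $\theta^0(s)=-sg'(s)/g(s)$ is convex and nondecreasing, and $\theta^1(s)=(T-s)g'(s)/g(s)$ is convex and nonincreasing.
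\end{definition}

For $g\propto s^\alpha(T-s)^\beta$ with $\alpha,\beta\ge0$, we have $\theta^0=\beta s/(T-s)-\alpha$ and $\theta^1=\alpha(T-s)/s-\beta$. These densities, including the uniform, are therefore of beta type. When $\alpha,\beta>0$, so are their small smooth perturbations on any compact subinterval.

\begin{theorem}\label{thm:main}
Let $N$ and $n$ be arbitrary, and suppose that one of the following holds.
\begin{enumerate}
\item[(A)] Each $f^i$ is regular, and $X$ is arbitrary.
\item[(B)] Each $f^i$ is a product of densities of beta type, and $X=\{x\ge0:\sum_ix^i_k\le1\text{ for every item }k\}$.
\end{enumerate}
Then:
\begin{enumerate}
\item[(i)] Problem \eqref{eq:primal} has a solution, and its value $\mathrm{Rev}$ equals the value of the relaxed problem.
\item[(ii)] With $\phi^i$ ranging over the virtual valuations of buyer $i$,
\begin{equation}\label{eq:dual}
\mathrm{Rev}=\inf_{\phi^1,\dots,\phi^N}\E\Big[\max_{x\in X}\sum_i\phi^i(z^i)\cdot x^i\Big].
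\end{equation}
\item[(iii)] In case (B) the infimum is attained. Whenever it is attained at $(\phi^i)$, every optimal mechanism maximizes $\sum_i\phi^i(z^i)\cdot x^i$ over $X$ at almost every profile.
\end{enumerate}
\end{theorem}

\begin{remark}
Independence and log-concavity do not suffice. Take one unit-demand buyer with $z$ uniform on $[1.5,2.5]^2$. On the strip $\sqrt{5/3}-1<z_1-z_2<1/3$, the optimal mechanism has $u>0$ and $q=(1/2,1/2)$ \cite{Pav11,TSN19}. Adding a small smooth function $\eta(z_1-z_2)$ supported in the strip is feasible for the relaxed problem. It changes the revenue by $\int\eta(\delta)(3\delta-2)\,d\delta$, which can be made positive.
\end{remark}

\begin{remark}
Regular distributions give positive probability to negative values. As usual in the linear model, a buyer cannot discard part of his allocation.
\end{remark}

\section{Exploring The Convex Envelope Method}\label{sec:env}

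In this section there is one buyer, and the seller has a cost in place of a feasibility constraint. A \emph{smooth cost} is a $C^\infty$ function $C:\R^n\to\R$ with $\kappa^{-1}I\le\nabla^2C\le\kappa I$ for some $\kappa$. We write $C^*$ for its Legendre transform.

In case (A), let $\cC$ be the set of all smooth costs and $\cU$ the set of convex functions in $\cW$. In case (B), let $\cC$ be the set of smooth costs $\sum_kC_k(q_k)$ with $C_k'(0)=0$, and $\cU$ the set of convex nondecreasing functions in $\cW$. In both cases $\cC$ is closed under positive combinations and under $C\mapsto C^*$.

\begin{theorem}\label{thm:smooth}
Let $f$ be as in (A) or (B), and let $C\in\cC$. There is $u\in\cU$ such that $\phi=\nabla C(\nabla u)$ is a virtual valuation with values in $\overline D$, and $R(u)=\E[\phi\cdot\nabla u]$. Consequently, for every $w\in\cW$ and every virtual valuation $\phi'$,
\begin{equation}\label{eq:chain}
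R(w)-\E C(\nabla w)\le\E C^*(\phi)=R(u)-\E C(\nabla u)\le\E C^*(\phi').
\end{equation}
\end{theorem}

The chain \eqref{eq:chain} follows from the first assertion, \eqref{eq:virtual} and the Fenchel--Young inequality. To prove the first assertion, define for $v\in C^{1,1}_{loc}$
\[
\cL v=B(z,\nabla C(\nabla v))-\tr\big(\nabla^2C(\nabla v)\,\nabla^2v\big).
\]
The trace equals $\dv\nabla C(\nabla v)$, so that
\begin{equation}\label{eq:div}
f\,\cL v=f+\dv\big(f\,(z-\nabla C(\nabla v))\big).
\end{equation}
We call $v$ a \emph{supersolution} on an open set if it is $C^{1,1}_{loc}$ there and $\cL v\ge0$ a.e.

\subsection{Regular distributions}

Let $\cS$ be the set of nonnegative convex supersolutions on $\R^n$. A function $w$ is \emph{superlinear} if $w(z)/|z|\to\infty$ as $|z|\to\infty$.

\begin{lemma}\label{lem:env}
Let $f$ be regular.
\begin{enumerate}
\item[(i)] Every member of $\cS$ is superlinear.
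\item[(ii)] Let $w\ge0$ be superlinear, and suppose that near each point it is the minimum of finitely many supersolutions. Then its convex envelope belongs to $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B$ is affine in $\xi$, the sets $K_\xi$ with $\xi$ in a cube are covered by those of the vertices of the cube. Thus $K_\xi$ is bounded, locally uniformly in $\xi$.

(i) Let $v\in\cS$. The trace in $\cL v$ is nonnegative, so by continuity $z\in K_{\nabla C(\nabla v(z))}$ for all $z$. Fix $p$, and for $0<\epsilon\le1$ let $z_\epsilon$ minimize $v(z)-p\cdot z+\epsilon|z|^2$. Then $\epsilon|z_\epsilon|^2\le v(0)+|p||z_\epsilon|$, so $\nabla v(z_\epsilon)=p-2\epsilon z_\epsilon$ is bounded. Hence $z_\epsilon$ is bounded. Letting $\epsilon\to0$ shows that $v(z)-p\cdot z$ is bounded below. As $p$ is arbitrary, $v$ is superlinear.

(ii) Let $v$ be the envelope. Fix $z$ and $p\in\partial v(z)$, and put $\xi=\nabla C(p)$ and $H=\nabla^2C(p)$. Since $w$ is continuous and superlinear, there is a finite convex combination with positive weights such that
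\[
z=\sum_j\lambda_jy_j,\qquad v(z)=\sum_j\lambda_jw(y_j).
\]
The supporting plane of $v$ at $z$ with slope $p$ lies below $w$ and touches it at each $y_j$. Also, for any vectors $h_j$,
\begin{equation}\label{eq:move}
v\Big(z+\sum_j\lambda_jh_j\Big)-v(z)\le\sum_j\lambda_j\big(w(y_j+h_j)-w(y_j)\big).
\end{equation}

{\bf Step 1:} We bound the averages of $w$ near $y_j$. Let $U$ be uniform on the centered ellipsoid for which its covariance is $H$. Near $y_j$ there is a supersolution $g\ge w$ with $g(y_j)=w(y_j)$, and the touching plane forces $\nabla g(y_j)=p$. Since $\nabla g$ is continuous and $\nabla^2g$ is locally bounded, we have $\tr(H\nabla^2g)\le B(y_j,\xi)+o(1)$ a.e.\ near $y_j$. In the coordinates $H^{-1/2}z$ this is a bound on the Laplacian. The mean value inequality therefore gives, as $r\to0$,
\begin{equation}\label{eq:mean}
0\le\E\,w(y_j+rU)-w(y_j)\le\tfrac{r^2}2\big(B(y_j,\xi)+o(1)\big),
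\end{equation}
where the first inequality comes from the touching plane. In particular $y_j\in K_\xi$, and hence $z\in K_\xi$.

{\bf Step 2:} We show that $v\in C^{1,1}_{loc}$. When $z$ ranges over a bounded set, so do $p$, $\xi$ and the $y_j$. The function $w$ is locally semiconcave. Applying \eqref{eq:move} with all $h_j=h$, and then with all $h_j=-h$, we get
\[
0\le v(z+h)+v(z-h)-2v(z)\le c|h|^2\qquad(|h|\le1),
\]
with $c$ uniform over that bounded set.

{\bf Step 3:} We show that $\cL v(z)\ge0$ when $v$ is twice differentiable at $z$. Take $h_j=r\tau_jU$ in \eqref{eq:move}, where $\tau_j\ge0$ and $\sum_j\lambda_j\tau_j=1$. By \eqref{eq:mean},
\[
\tr(H\nabla^2v(z))\le\sum_j\lambda_j\tau_j^2B(y_j,\xi).
\]
If some $B(y_j,\xi)=0$, let only that $\tau_j$ be nonzero. The right-hand side is then $0\le B(z,\xi)$. Otherwise take $\tau_j$ proportional to $1/B(y_j,\xi)$. The right-hand side becomes $\big(\sum_j\lambda_j/B(y_j,\xi)\big)^{-1}$, which is at most $B(z,\xi)$ by regularity.\qed
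\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:smooth} in case (A):}

{\bf Step 1:} We show that $\cS$ has a least element. It contains $v_0=C^*+C(0)$, for which $\cL v_0=1$. By Lemma \ref{lem:env}, applied to their minimum, any two members of $\cS$ have a common lower bound in $\cS$. So there is a decreasing sequence $v_j\in\cS$ that converges to the pointwise infimum of $\cS$ on a countable dense set. Its limit $u$ is convex, hence continuous, and lies below every member of $\cS$.

The gradients $\nabla v_j$ are locally uniformly bounded. So are the Hessians, since $\tr\nabla^2v_j\le\kappa B(z,\nabla C(\nabla v_j))$. Hence $u\in C^{1,1}_{loc}$ and $\nabla v_j\to\nabla u$ locally uniformly. The inequality $\dv\nabla C(\nabla v_j)\le B(z,\nabla C(\nabla v_j))$ passes to the limit in the sense of distributions, and so $u\in\cS$.

{\bf Step 2:} We show that $u\,\cL u=0$ a.e. Otherwise $u$ has a second-order Taylor polynomial $g_0$ at a point $z_0$ with $u(z_0)>0$ and $\cL u(z_0)>0$. Put
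\[
g=g_0+\eta|z-z_0|^2-\eta r^2/4.
\]
Choose $\eta>0$ small, and then $r$ small. On the ball $|z-z_0|\le r$ we then have $g>0$ and $\cL g>0$, and near its boundary $g>u$. Let $w=\min(u,g)$ in the ball and $w=u$ outside. By Lemma \ref{lem:env}, the convex envelope of $w$ belongs to $\cS$. It is smaller than $u$ at $z_0$, a contradiction.

{\bf Step 3:} We verify the assertion. Let $\phi=\nabla C(\nabla u)$. Since $u$ is convex and $0\le u\le v_0$, both $\nabla u$ and $\phi$ grow at most linearly. Thus $u\in\cU$ and $\phi\in L^2(f)$. For $w\in\cW$ and a smooth compactly supported cutoff $0\le\chi\le1$, \eqref{eq:div} gives
\begin{equation}\label{eq:parts}
\E[\chi w\,\cL u]=\E\big[\chi\,(w-(z-\phi)\cdot\nabla w)\big]-\E\big[w\,(z-\phi)\cdot\nabla\chi\big].
\end{equation}
Take $\chi(z)=\chi_1(z/r)$, with $\chi_1=1$ near $0$, and let $r\to\infty$. Then $(z-\phi)\cdot\nabla\chi$ is uniformly bounded and tends to $0$ pointwise. So the right-hand side tends to $\E[\phi\cdot\nabla w]-R(w)$. The left-hand side is nonnegative, and it vanishes for $w=u$.\qed

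\begin{corollary}\label{cor:bunch}
Let $f$ be Gaussian and $C$ a smooth cost. In the profit-maximizing mechanism, distinct types with positive utility receive distinct allocations.
\end{corollary}

\begin{proof}
By strict convexity of $C$, the function $u$ above is the unique optimum. It solves $\cL u=0$ on $\{u>0\}$, so it is $C^2$ there by interior Schauder regularity. Suppose that $y_1\ne y_2$ lie in this set and have the same gradient $p$. Then $u$ is affine and positive between them, and at their midpoint $z$ convexity gives $2\nabla^2u(z)\le\nabla^2u(y_1)+\nabla^2u(y_2)$. With $\xi=\nabla C(p)$, the equation yields $2B(z,\xi)\le B(y_1,\xi)+B(y_2,\xi)$. This contradicts the strict concavity of $B(\cdot,\xi)$.\qed
\end{proof}

\subsection{Distributions of beta type}

Now $D=\prod_k(0,T_k)$. We keep working on $\R^n$, and encode the boundary conditions in $B$.

\medskip\noindent{\bf Proof of Theorem \ref{thm:smooth} in case (B):}

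{\bf Step 1:} We extend $B$. For a density of beta type, the monotonicity assumptions show that $g'/g$ is bounded below near $0$ and above near $T$. Hence $\theta^0(0+)\le0$ and $\theta^1(T-)\le0$, and these limits are finite by convexity. Extend both functions to $[0,T]$ by taking limits. Let $\theta^0$ be constant on $(-\infty,0]$ and $+\infty$ on $(T,\infty)$. Let $\theta^1$ be constant on $[T,\infty)$ and $+\infty$ on $(-\infty,0)$. With $0\cdot\infty=0$, define on $\R^n\times\overline D$
\[
B(z,\xi)=n+1-\sum_k\Big[\Big(1-\frac{\xi_k}{T_k}\Big)\theta_k^0(z_k)+\frac{\xi_k}{T_k}\,\theta_k^1(z_k)\Big].
\]
This agrees with \eqref{eq:B} for $z\in D$. It is upper semicontinuous, bounded above, and concave in $z$.

Let $Q=(\nabla C)^{-1}(\overline D)$, a box with lowest corner $0$. Let $h$ be its support function, $N_Q$ its normal cone, and $\pi$ the projection onto $\overline D$. The monotonicity of $\theta^0_k$ and $\theta^1_k$ gives
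\begin{equation}\label{eq:mono}
B(y+d,\nabla C(p))\ge B(y,\nabla C(p))\qquad\text{for }p\in Q,\ d\in N_Q(p).
\end{equation}
Let $\cS$ now consist of the nonnegative convex supersolutions on $\R^n$ with gradient in $Q$. It contains $v_0(z)=\max_{p\in Q}(p\cdot z-C(p))+C(0)$, because $\nabla C(\nabla v_0)=\pi$ and $B(z,\pi(z))\ge n+1$. For $v\in\cS$, finiteness of $B$ forces $C_k'(\partial_kv)$ to equal $0$ when $z_k\le0$, and $T_k$ when $z_k\ge T_k$. Therefore
\begin{equation}\label{eq:ext}
v(z)=v(\pi(z))+h(z-\pi(z)).
\end{equation}

{\bf Step 2:} We adapt Lemma \ref{lem:env}(ii). Let $w$ be the minimum of two members of $\cS$, or a member lowered by a quadratic on a ball inside $D$ as in Step 2 of case (A). For the quadratic, $\cL$ is computed from \eqref{eq:B}. Then $w$ satisfies \eqref{eq:ext}. In place of the convex envelope, use
\[
v(z)=\min\Big\{\sum_j\lambda_jw(y_j)+h(d):\ z=\sum_j\lambda_jy_j+d,\ y_j\in\overline D\Big\},
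\]
where the $\lambda_j$ are convex weights. The minimum is attained by compactness. The function $v$ is convex, its subgradients lie in $Q$, and $0\le v\le w$.

For a minimizing representation and $p\in\partial v(z)$, the supporting plane again touches $w$ at each $y_j$. Moreover $h(d)=p\cdot d$, that is, $d\in N_Q(p)$. Inequality \eqref{eq:move} still holds. So does \eqref{eq:mean}, which needs only upper semicontinuity of $B$. As before $v\in C^{1,1}_{loc}$. Taking all $\tau_j=1$, and using concavity and \eqref{eq:mono}, we obtain a.e.
\[
\tr(H\nabla^2v(z))\le\sum_j\lambda_jB(y_j,\xi)\le B(z-d,\xi)\le B(z,\xi).
\]
Thus $v\in\cS$.

{\bf Step 3:} We conclude. Steps 1 and 2 of case (A) now apply, with Fatou's lemma and upper semicontinuity used for the limit in $B$. They give a least element $u\in\cS$ with $u\,\cL u=0$ a.e.\ on $D$. It is nondecreasing since $\nabla u\in Q$. The field $\phi=\nabla C(\nabla u)$ is Lipschitz on $\overline D$, takes values in $\overline D$, and has $\phi_k=z_k$ on the faces $z_k\in\{0,T_k\}$.

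In \eqref{eq:parts} take $\chi=\prod_k\chi_k(z_k)$, where $\chi_k$ is supported in $(0,T_k)$, equals $1$ on $[\epsilon,T_k-\epsilon]$, and has $|\chi_k'|\le2/\epsilon$. Then $(z-\phi)\cdot\nabla\chi$ is uniformly bounded and tends to $0$ pointwise as $\epsilon\to0$. The proof ends as in case (A).\qed

\section{On Extending to Many Buyers and Feasibility Constraints}\label{sec:many}

Theorem \ref{thm:smooth} gives one convex function for each cost. The next result gives one that improves on a given $w$ for all costs simultaneously.

\begin{theorem}\label{thm:rearr}
Let $f$ be as in (A) or (B), and let $w\ge0$ be Lipschitz. There is $u\in\cU$ with $R(u)\ge R(w)$ and $\E G(\nabla u)\le\E G(\nabla w)$ for the following functions $G$: all convex $G:\R^n\to\R$ in case (A), and all $G(q)=(q_k-s)_+$ with $s\ge0$ in case (B).
\end{theorem}

\begin{proof}
{\bf Step 1:} We treat finitely many costs. Fix $C_1,\dots,C_l\in\cC$ with $C_1(q)=|q|^2$, and fix $\epsilon>0$. The functionals
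\[
F_0(u)=R(u)-R(w),\qquad F_j(u)=\E C_j(\nabla w)-\E C_j(\nabla u)
\]
are concave on $\cU$. We claim that some $u\in\cU$ has $F_j(u)\ge-\epsilon$ for all $0\le j\le l$.

If not, separation in $\R^{l+1}$ gives a probability vector $\lambda$ with $\sum_j\lambda_jF_j\le-\epsilon$ on $\cU$. The sum $F_0+F_1$ is bounded above, because $z\cdot q-|q|^2\le|z|^2/4$. So we may increase $\lambda_0$ and $\lambda_1$ by the same small amount and still have $\sum_j\lambda_jF_j<0$ on $\cU$. This contradicts \eqref{eq:chain} for the cost $\sum_{j\ge1}\lambda_jC_j/\lambda_0$.

{\bf Step 2:} We pass to all costs. The set of $u$ found in Step 1 is compact under local uniform convergence. Indeed, $\E|\nabla u|^2$ and $\E u$ are bounded on it. Its members are convex and nonnegative, so any sequence of them has a locally uniformly convergent subsequence. Along it the gradients converge a.e.\ and weakly in $L^2(f)$, and Fatou's lemma preserves the inequalities.

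By the finite intersection property, some $u\in\cU$ has $R(u)\ge R(w)$ and $\E C(\nabla u)\le\E C(\nabla w)$ for all $C\in\cC$.

{\bf Step 3:} We remove smoothness. Mollifying a Lipschitz convex $G$ at scale $\epsilon$ and adding $\epsilon|q|^2$ gives a smooth cost within $O(\epsilon)(1+|q|^2)$ of $G$. In case (B), first shift $G$ to the right by $\epsilon$, so that the derivative at $0$ vanishes. Let $\epsilon\to0$. In case (A), general convex functions follow by monotone convergence.\qed
\end{proof}

We use the following form of Strassen's theorem \cite{Str65}. If $Y,Y'$ are integrable random vectors with $\E G(Y)\le\E G(Y')$ for all convex $G$, they can be coupled so that $\E[Y'\mid Y]=Y$. If $Y,Y'$ are integrable nonnegative random variables with $\E(Y-s)_+\le\E(Y'-s)_+$ for all $s\ge0$, they can be coupled so that $\E[Y'\mid Y]\ge Y$.

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}:}

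{\bf Step 1:} We turn a feasible point $(x,w^1,\dots,w^N)$ of the relaxed problem into a feasible point of \eqref{eq:primal} with no less revenue. Let $u^i$ be obtained from $w^i$ by Theorem \ref{thm:rearr}. It suffices to find an allocation rule with interim allocations $\nabla u^i$.

In case (A), couple $Y=\nabla u^i$ with $Y'=\nabla w^i$. Given the report $z^i$, draw $Y'$ from its conditional law given $Y=\nabla u^i(z^i)$. Then draw $\tilde z^i$ from $f^i$ conditioned on $\nabla w^i(\tilde z^i)=Y'$. The substitute report $\tilde z^i$ has density $f^i$, and
\[
\E[\nabla w^i(\tilde z^i)\mid z^i]=\nabla u^i(z^i).
\]
Do this independently for all buyers, and use the rule $\E[x(\tilde z)\mid z]\in X$. The substitute reports of the other buyers have their original distributions. So the interim allocation of buyer $i$ is $\nabla u^i$.

In case (B), treat each item $k$ separately, with $Y=\partial_ku^i$ and $Y'=\partial_kw^i$. This is allowed because $X$ is a product over items. Buyer $i$ then receives item $k$ with interim probability at least $\partial_ku^i(z^i)$. Scaling down his share by a factor that depends only on $z^i$ gives equality.

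{\bf Step 2:} We show that the relaxed problem has a solution, with value given by \eqref{eq:dual}. For $q\in L^2(f;\R^n)$, let
\[
\rho(q)=\sup\{R(w):w\in\cW,\ \nabla w=q\},\qquad\sup\emptyset=-\infty.
\]
This functional is concave and positively homogeneous, with $\rho(0)=0$ and $\rho(q)\le\E[z\cdot q]$.

Suppose that $\nabla w_j\to q$ in $L^2(f)$ and $R(w_j)\to a\in\R$. Then $\E w_j$ is bounded. By the Poincar\'e inequality and Rellich's theorem, a subsequence converges a.e.\ to some $w\ge0$ with $\nabla w=q$, and Fatou's lemma gives $w\in\cW$ and $R(w)\ge a$. Hence $\rho$ is upper semicontinuous, and its supremum is attained when finite. So $\rho$ is the infimum of the continuous linear functionals above it. By \eqref{eq:virtual}, these are exactly the virtual valuations.

The relaxed value is therefore $\sup_x\inf_\phi\E\sum_i\phi^i\cdot x^i$. The allocation rules form a weakly compact convex subset of $L^2$, and the payoff is bilinear and separately continuous. By the minimax theorem \cite{Sio58}, the supremum is attained and equals the right-hand side of \eqref{eq:dual}. Together with Step 1, this proves (i) and (ii).

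{\bf Step 3:} We prove (iii). In case (B), fix all virtual valuations except $\phi^i$. The objective in \eqref{eq:dual} is $\E\sum_kG_k(\phi^i_k)$, where
\[
G_k(s)=\E\max\big(s,\,0,\,\max_{j\ne i}\phi^j_k\big)
\]
is convex, Lipschitz, and constant on $(-\infty,0]$. As in Step 3 of Theorem \ref{thm:rearr}, approximate $\sum_kG_k$ by some $C^*\in\cC$. By \eqref{eq:chain}, we can replace $\phi^i$ by a virtual valuation with values in $\overline{D^i}$, raising the objective by arbitrarily little. Do this for each buyer in turn. The infimum may thus be taken over a weakly compact set, on which the convex continuous objective attains its minimum.

Finally, if $(\phi^i)$ attains the infimum and a mechanism is optimal, then
\[
\mathrm{Rev}=\sum_iR^i(u^i)\le\E\sum_i\phi^i\cdot x^i\le\E\max_{y\in X}\sum_i\phi^i\cdot y^i=\mathrm{Rev}.
\]
So $x$ maximizes the virtual surplus almost everywhere.\qed

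\begin{remark}
In case (B), parts (i) and (ii) also allow exponential and Gamma factors $g\propto s^\alpha e^{-\lambda s}$, $\alpha\ge0$. The densities $g_j\propto s^\alpha(1-\lambda s/j)_+^j$ are of beta type, converge to $g$, and are bounded by a multiple of $g$. Apply Theorem \ref{thm:rearr} to them. The resulting convex functions have uniformly bounded gradients and means, so a subsequence converges. Dominated convergence then gives Theorem \ref{thm:rearr} in the limit, which is all that Steps 1 and 2 use.
\end{remark}

\section{Optimal Mechanisms for Two Gaussian Items}\label{sec:two}

Let $N=1$ and $n=2$, and let $f$ be any nondegenerate Gaussian density. Let $X$ be a convex polygon with nonempty interior and with $0$ as a vertex. The triangle with vertices $(0,0),(1,0),(0,1)$ gives a unit-demand buyer, and $[0,1]^2$ gives an additive buyer. We call the vertices \emph{deterministic} allocations and all other points \emph{lotteries}.

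Integration by parts gives $R(u)=\int u\mu$, where $\mu=-3f-z\cdot\nabla f$. The function $\mu$ is negative inside the ellipse $K=K_0$ and positive outside. For an edge $e$ of $X$ with outward unit normal $\nu_e$, define
\[
M_e(z)=\int_0^\infty\mu(z+t\nu_e)\,dt,\qquad G_e=\{z\in K:M_e(z)\le0\}.
\]
These sets are explicit. Choose linear coordinates $(\zeta_1,\zeta_2)$ in which the covariance is the identity and $\nu_e$ points along the positive $\zeta_2$-axis. Let $(a_1,a_2)$ be the mean in these coordinates, and let $\Lambda=\Phi'/(1-\Phi)$ be the standard normal hazard rate. Integrating in $\zeta_2$ shows that $M_e$ is a positive function times
\begin{equation}\label{eq:curve}
\zeta_1(\zeta_1-a_1)+\zeta_2\,\Lambda(\zeta_2-a_2)-2.
\end{equation}

Given prices $p=(p_v)$ for the vertices $v$ of $X$, with $p_0=0$, let $u_p(z)=\max_v(v\cdot z-p_v)$. The menu $\mathcal M(p)$ offers each vertex $v$ at price $p_v$, and each lottery $q$ on an edge $e$ at price
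\begin{equation}\label{eq:price}
\max_{z\in G_e}\big(q\cdot z-u_p(z)\big).
\end{equation}
This is the lowest price at which no type in $G_e$ strictly prefers $q$ to the deterministic options.

\begin{theorem}\label{thm:two}
\begin{enumerate}
\item[(i)] Every optimal mechanism has the utility function of $\mathcal M(p)$ for some $p$. The optimum is thus found by maximizing over two prices for a unit-demand buyer, and over three for an additive buyer.
\item[(ii)] In an optimal mechanism, each individual lottery is chosen with probability zero. So the mechanism is either deterministic or sells a continuum of lotteries.
\item[(iii)] If posted prices $(p_1,p_2)$ are optimal for a unit-demand buyer, then $(p_1,p_2)\in G_e$ for all three edges $e$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \ref{app:two}.\qed
\end{proof}

\begin{remark}
The continuum does occur. Take a unit-demand buyer with independent $N(m,1)$ values, where $m=\frac34\sqrt{2\pi}\approx1.88$. Suppose that a finite menu were optimal. Its average with its mirror image would be optimal, symmetric and, by (ii), deterministic. The common price would then maximize the strictly log-concave function $p\,(1-\Phi(p-m)^2)$, and so would equal $m$. But for the edge joining $(1,0)$ and $(0,1)$, expression \eqref{eq:curve} at $z=(m,m)$ equals $3/\sqrt2-2>0$, contradicting (iii). By contrast, five menu items always suffice for the uniform distributions of \cite{TSN19}.
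\end{remark}

\section{Conclusion and Future Work}\label{sec:end}

We showed that the global incentive constraints are redundant for regular valuations under any feasibility constraint, and for additive buyers with values of beta type. For these distributions the dual approach needs no shuffling measure. Optimal mechanisms can also be found by unrestricted local variations, as we did for two Gaussian items.

Several questions remain. We do not know for which $X$ the infimum in \eqref{eq:dual} is attained in case (A). Our regularity condition is only sufficient, and we do not know the exact class of densities for which Theorem \ref{thm:rearr} holds. Finally, for more items or more buyers our results characterize the optimum but give no closed form.

\appendix
\section{Proofs from Section \ref{sec:two}}\label{app:two}

\noindent{\bf Proof of Theorem \ref{thm:two}:} Let $u$ be optimal. Then $\inf u=0$. By Theorem \ref{thm:main}, $u$ maximizes $\int w\mu$ over all Lipschitz $w\ge0$ with $\nabla w\in X$, convex or not.

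{\bf Step 1:} We show that boundary allocations suffice; compare Pavlov \cite{Pav11b}. For $q\in\R^2$, put $P(q)=\max_{y\in K}(q\cdot y-u(y))$, so that $\partial P(q)\subseteq K$. Let $\hat u(z)$ and $\tilde u(z)$ be the maxima of $q\cdot z-P(q)$ over $X$ and over $\partial X$, respectively. Then $\hat u\ge u$, with equality on $K$. Off $K$ we have $\tilde u=\hat u$, because an interior maximizer $q$ would give $z\in\partial P(q)$.

The feasible function $\max(\tilde u,0)$ is therefore at most $u$ where $\mu\le0$, and at least $u$ where $\mu>0$. By optimality it equals $u$. It follows that $\hat u=u$, so $P=u^*$ on $X$. In particular $P(0)=0$, and so $\tilde u=u$. Thus
\[
u=\max_ew_e,\qquad\text{where }w_e(z)=\max_{q\in e}\big(q\cdot z-P(q)\big).
\]
Also, for $q\in X$, we have $q\in\partial u(z)$ if and only if $z\in\partial P(q)+N_X(q)$. Set $p_v=P(v)$, and note that $u\ge u_p$.

{\bf Step 2:} We describe the types that buy from an edge $e=[v,v+d]$. Let $\alpha\le\beta$ be the one-sided derivatives of $\theta\mapsto P(v+\theta d)$ at the two ends of $[0,1]$. If $d\cdot z\notin(\alpha,\beta)$, a vertex attains $w_e(z)$, and so $w_e(z)\le u_p(z)$. If $d\cdot z\in(\alpha,\beta)$, only lotteries attain it.

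Let $J=(\alpha,\beta)$ if $\alpha<\beta$, and $J=\{\alpha\}$ otherwise. For $\delta\in J$, some lottery $q\in e$ attains $w_e$ on the line $d\cdot z=\delta$, and $\delta\in d\cdot\partial P(q)$. By Step 1, the set
\[
L_\delta=\{z:d\cdot z=\delta,\ u(z)=w_e(z)\}
\]
is a ray in the direction $\nu_e$, starting at a point $s(\delta)\in K$. At every other point of the ray, $u$ has slope $\max_{q\in X}q\cdot\nu_e$ along $\nu_e$ on both sides, so all its subgradients there lie on $e$.

Let $w_{-e}=\max_{e'\ne e}w_{e'}$. This is nonnegative, since the vertex $0$ lies on two edges. For $\delta\in(\alpha,\beta)$, we have $w_e>w_{-e}$ on $L_\delta\setminus\{s(\delta)\}$, and $w_e<w_{-e}$ on the part of the line outside $L_\delta$. Both conditions are open, so $s$ is continuous on $(\alpha,\beta)$.

{\bf Step 3:} We show that $s(\delta)\in G_e$ for $\delta\in J$. Suppose first that $\alpha<\beta$, and let $\eta\in C_c^1((\alpha,\beta))$. For small $|\epsilon|$, the function $\max(w_e+\epsilon\eta(d\cdot z),w_{-e})$ is feasible for the relaxed problem. Differentiating the revenue at $\epsilon=0$ gives $\int\eta(\delta)M_e(s(\delta))\,d\delta=0$. Hence $M_e(s(\delta))=0$ on $(\alpha,\beta)$.

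Suppose next that $\alpha=\beta$. As in \cite{Tha04}, we add a discounted lottery. Let $\ell(z)=q\cdot z-P(q)$ for the midpoint $q$ of $e$, and let $u_\epsilon=\max(u,\ell+\epsilon)$. Then
\[
0\le u_\epsilon-u\le\big(\epsilon-|d\cdot z-\alpha|/2\big)_+.
\]
On the line $d\cdot z=\alpha$, we have $u>\ell$ outside $L_\alpha$, and $\partial u=e$ on $L_\alpha\setminus\{s(\alpha)\}$. Rescaling $d\cdot z-\alpha$ by $\epsilon$ and using dominated convergence, we get
\[
\epsilon^{-2}\int(u_\epsilon-u)\mu\ \to\ \frac2{|d|}M_e(s(\alpha)).
\]
So $M_e(s(\alpha))\le0$. This also proves (iii), since under posted prices all three rays start at $(p_1,p_2)$.

{\bf Step 4:} We show that $u=u_p$ at $s(\delta)$ for $\delta\in J$. If $\alpha=\beta$, this follows from $w_e\le u_p\le u$. So assume $\alpha<\beta$.

By \eqref{eq:curve}, the set $\Gamma_e=\{M_e=0\}$ has the equation
\[
(\zeta_1-a_1/2)^2=2+a_1^2/4-\zeta_2\Lambda(\zeta_2-a_2).
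\]
The right-hand side is positive and bounded for $\zeta_2\le0$. For $\zeta_2\ge0$ it has negative derivative and tends to $-\infty$. Thus $\Gamma_e$ is a connected, unbounded, real-analytic curve. It lies in no line, and it lies in a half-strip of direction $-\nu_e$. By analyticity, $\Gamma_e\cap K$ meets any line, and any $\Gamma_{e'}$ with $e'\ne e$, in finitely many points.

At $z=s(\delta)$ we have $u=w_{e'}$ for some $e'\ne e$. Suppose that $u(z)>u_p(z)$. Then $z$ lies on one of the rays of $e'$, with parameter in the open interval of $e'$. Since $u$ has a subgradient at $z$ outside $e'$, the point $z$ is the start of that ray. By Step 3, $z\in\Gamma_e\cap\Gamma_{e'}\cap K$. This can happen for only finitely many $\delta$, and so, by continuity, for none.

{\bf Step 5:} We prove (i). We claim that $w_e\le u_p$ on $G_e$. Only points $z$ with $\delta=d\cdot z\in(\alpha,\beta)$ need an argument. On each chord of $K$ parallel to $\nu_e$, the function $M_e$ is strictly increasing in the direction $\nu_e$. So $z=s(\delta)-t\nu_e$ with $t\ge0$. The function $u_p-w_e$ is nonincreasing in the direction $\nu_e$ and vanishes at $s(\delta)$, which proves the claim.

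For $q\in e$ and $z\in G_e$, the claim gives $q\cdot z-u_p(z)\le P(q)$. Conversely, let $q\in e$ be a lottery. By convexity of $P$ on $e$, $P(q)$ is the supremum of $q\cdot z-w_e(z)$ over $d\cdot z\in J$. This expression depends only on $d\cdot z$, so it may be evaluated at the points $s(\delta)\in G_e$, where $w_e=u_p$. Hence $P(q)$ equals \eqref{eq:price}.

{\bf Step 6:} We prove (ii). By Step 1, almost every type chooses a point of $\partial X$. Suppose that a lottery $q\in e$ is chosen with positive probability. Then it attains $w_e$ for an open interval of $\delta$ in $(\alpha,\beta)$. By Step 4, each corresponding $s(\delta)$ lies on one of the finitely many lines $(q-v')\cdot z=P(q)-p_{v'}$, with $v'$ a vertex. So $\Gamma_e\cap K$ meets some line in infinitely many points, a contradiction.\qed

\end{document}
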